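\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mf}{\mathfrak}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Central values of exceptional $L$-functions\\ and residual Eisenstein cohomology}
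\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the exterior cube $L$-function of $PGL_6$, the half-spin $L$-function of $PGSO_{12}$, and the degree $56$ $L$-function of $E_7$. For generic or tempered cohomological cusp forms over any number field, under conditions on the weight, we prove that vanishing at the center is invariant under $\Aut(\C)$, as Deligne conjectured.

For $PU(5,1)$ and $PGSO(2,10)$ over $\Q$, we also prove that the quotient of the central value by the next critical value is an algebraic multiple of a power of $\pi$. The Harder--Raghuram method does not apply to these quotients. We find them instead in the Lefschetz operator acting on residual classes of exceptional Shimura varieties.
\end{abstract}

\section*{Introduction}

Let $G$ be an adjoint, absolutely simple group of type $E_6$, $E_7$ or $E_8$ over a number field $F$, and suppose that its Heisenberg parabolic subgroup $P=MN$ is defined over $F$. The Eisenstein series induced from $P$ give rise to a symplectic $L$-function. Deligne \cite[Conjectures 2.7 and 2.8]{De} predicts that its vanishing at the center is preserved by Galois conjugation, and that its critical values are algebraic up to periods. This paper establishes results of both kinds. We first introduce the $L$-function.

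The Lie algebra of $N$ is graded as $\mf n_1\oplus\mf n_2$, with $\dim\mf n_1=2m$ and $\dim\mf n_2=1$, and $M$ acts on $\mf n_2$ through the highest root $\alpha$. The center of $M$ is $A=\alpha^\vee(\mathbb G_m)$. Put $H=M/A$, and let $r$ be the representation of ${}^LH$ on the analogue of $\mf n_1$ in the dual group. For split $G$ these data are as follows.
\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
$G$ & $H$ & $r$ & $m$\\
\hline\hline
$E_6$ & $PGL_6$ & exterior cube & $10$\\
$E_7$ & $PGSO_{12}$ & half-spin & $16$\\
$E_8$ & adjoint $E_7$ & minuscule & $28$\\
\hline
\end{tabular}
\end{center}

Let $\tau$ be a cuspidal automorphic representation of $H(\A)$, and let $U$ be an irreducible algebraic representation of $H(F\otimes_\Q\C)$ of highest weight $\mu$. Our first standing assumption is
\begin{equation}\label{A1}
\tau_\infty\text{ is tempered, and cohomological with coefficients in }U.\tag{A.1}
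\end{equation}
For each root $\beta$ in $\mf n_1\otimes_\Q\C$, the number $h_\beta=\langle\mu+\rho_H,\beta^\vee\rangle$ lies in $\frac12+\Z$. Our second is
\begin{equation}\label{A2}
|h_\beta|\geq\tfrac32\text{ for all }\beta,\tag{A.2}
\end{equation}
which says that $s=\frac32$ is critical, along with the center $s=\frac12$. For a sufficiently large finite set $S$ of places we write
\[L^S(s,\tau)=L^S(s,\tau,r),\qquad Q^S(s,\tau)=\frac{L^S(s,\tau)}{L^S(s+1,\tau)}.\]
These functions are meromorphic \cite{La}, and we will see that both are holomorphic at $s=\frac12$.

Given $\sigma\in\Aut(\C)$, a \textit{$\sigma$-conjugate} of $\tau$ is a cuspidal $\tau'$ which satisfies \eqref{A1} for ${}^\sigma U$ and has $\tau'_f\cong{}^\sigma\tau_f$. When conjugates are involved we require
\begin{equation}\label{A3}
\mu\text{ is regular, or }H=PGL_6.\tag{A.3}
\end{equation}

\begin{introthm}\label{thmA}
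Assume \eqref{A1}--\eqref{A3}, and let $\sigma\in\Aut(\C)$. Then $\tau$ has a $\sigma$-conjugate, and for any such $\tau'$:
\begin{enumerate}
\item[(a)] $Q^S(\hf,\tau)=0$ if and only if $Q^S(\hf,\tau')=0$.
\item[(b)] Suppose that each of $\tau$, $\tau'$ is globally generic or tempered outside $S$, as is always the case for $H=PGL_6$. Then
\[L^S(\hf,\tau)=0\iff L^S(\hf,\tau')=0.\]
\end{enumerate}
\end{introthm}

Suppose now that $F=\Q$ and $G(\R)$ is of Hermitian type. Then $H(\R)$ is locally isomorphic to $SU(5,1)$ or $SO(2,10)$, and we obtain an algebraicity theorem.

\begin{introthm}\label{thmB}
Assume that $F=\Q$, that $G(\R)$ is of Hermitian type, and that \eqref{A1} and \eqref{A2} hold.
\begin{enumerate}
\item[(a)] The number $\pi^mQ^S(\hf,\tau)$ is algebraic.
\item[(b)] There is $\gamma\in\Qb^\times$, depending only on $G$, such that if $\mu$ is regular and $\tau'$ is a $\sigma$-conjugate of $\tau$, then
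\[\sigma\bigl(\gamma\pi^mQ^S(\hf,\tau)\bigr)=\pm\gamma\pi^mQ^S(\hf,\tau').\]
\end{enumerate}
\end{introthm}

Neither theorem restricts the ramification of $\tau$, and neither uses the endoscopic classification. Theorem \ref{thmB}(a) does not need \eqref{A3}, so it covers holomorphic forms of scalar weight (Example \ref{exhol}). There are also limits to what we prove. We do not treat weights for which the center is the only critical point, the quotients at other critical points, or Gross's stronger conjecture that the order of vanishing is Galois invariant.

Here is an outline of the proofs. The intertwining operator in the constant term contains the factor
\[Q^S(s,\tau)\frac{\zeta_F^S(2s)}{\zeta_F^S(2s+1)},\]
so if $Q^S(\hf,\tau)\neq0$ there is a residual representation at $s=\frac12$. For Theorem \ref{thmA}, we characterize its existence by a property of restriction to the boundary in Betti cohomology. That property is Galois invariant.

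For Theorem \ref{thmB}, let $d$ be the dimension of the Shimura variety of $G$. The residual representation contributes to intersection cohomology in degrees $d-1$ and $d+1$. The classes in degree $d+1$ are pushed forward from the cusp attached to $P$, and those in degree $d-1$ restrict injectively to it. The Lefschetz operator connects the two degrees and is rational. Going from the cusp to degree $d+1$, down to degree $d-1$, and back to the cusp multiplies the class of $\tau$ by an algebraic multiple of $\pi^mQ^S(\hf,\tau)$.

\subsection*{Previous results}

Residual classes were used to prove Galois invariance of central zeros by Clozel and Kret \cite{CK}, who also describe earlier work of M{\oe}glin and of Grobner and Raghuram. Clozel, Kret and Ta\"ibi \cite{CKT} extended this to arbitrary number fields. Their results concern standard and Rankin--Selberg $L$-functions of self-dual or conjugate self-dual representations, assume an analogue of \eqref{A2}, and rely on Arthur's classification. Theorem \ref{thmA} follows the same general strategy. Since the classification is unavailable for our groups, we work with the boundary alone. The nonvanishing of residual classes of lowest degree goes back to Rohlfs and Speh \cite{RS}.

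Harder and Raghuram \cite{HR} obtain quotients of consecutive critical values by comparing two boundary classes of the same degree; see also \cite{BR} and, for $G_2$ over totally imaginary fields, \cite{HJ1}. In our setting the two Kostant degrees differ. HosseiniJafari \cite{HJ2} shows that, at a real place, this obstruction is present for all but two of the maximal parabolics of split exceptional groups, and in particular for the Heisenberg parabolics. Harder studied the unequal degree situation for $Sp_4$ in \cite{Ha}. For spin $L$-functions, algebraicity is known for $GSp_6$ by Eischen, Rosso and Shah \cite{ERS}. We know of no earlier result for the half-spin $L$-function of degree $32$.

For real groups with discrete series, the induced representations of Section \ref{secarch} were described by Mundy \cite[\S2]{Mu}, and Proposition \ref{propJ}(b) adapts an argument of his. He also proves that the residual classes of degree $d+1$ vanish in ordinary cohomology. Formula \eqref{eqpush} is a compactly supported counterpart of that statement.

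\subsection*{Notation and conventions}

The root spaces of $\pm\alpha$ define a homomorphism $SL_2\to G$ over $F$. Let $w_0$ be the image of the standard Weyl element. Conjugation by $w_0$ inverts $A$ and is trivial on $H$.

At the archimedean places we choose Cartan involutions $\theta$ preserving $M$, such that $w_0$ lies in the identity component $K$ of the maximal compact subgroup. If $F=\Q$, we take $\theta$ to be defined over the real closed field $\Qb\cap\R$. Put $K_M=K\cap M(F_\infty)$. Lie algebras in cohomology are those of the real points of the restriction of scalars to $\Q$.

Haar measures at finite places take rational values on compact open sets, and $N(F)\backslash N(\A)$ has volume $1$. The set $S$ contains the archimedean places. Outside $S$, the data $G$, $P$, $M$, $w_0$, $\tau$, the measures, and a fixed Whittaker datum when $G$ is quasisplit, are unramified with respect to a hyperspecial subgroup $K^S$.

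We write $I(s)$ for the normalized induction of $\tau\otimes|\alpha|^s$ to $G(\A)$. Its local, archimedean and finite parts are $I_v(s)$, $I_\infty(s)$ and $I_f(s)$. The intertwining operator attached to $w_0$ is $\cM(s):I(s)\to I(-s)$. Finally, $t$ is the function $\log|\alpha|$, extended to $G(\A)$ by the Iwasawa decomposition.

\section{The $SL_2$ case}

The argument for Theorem \ref{thmB} makes sense for $SL_2$, where $m=0$. There it reduces to the classical computation of the volume of the modular curve by Eisenstein series, which we recall as a guide.

The series $\sum_\delta\mathrm{Im}(\delta z)^{s+1/2}$ for $SL_2(\Z)$ has constant term
\[y^{1/2+s}+a(s)\frac{\zeta(2s)}{\zeta(2s+1)}\,y^{1/2-s},\qquad a(s)=\int_\R\frac{dx}{(1+x^2)^{s+1/2}}.\]
Since $a(\frac12)=\pi$, its residue at $s=\frac12$ is $R=\pi/(2\zeta(2))$. Put $t=\log y$, and choose $f\in C_c^\infty(\R)$ of integral $1$. Then $f(t)\,dx\wedge dt$ is a rational class with compact support on the cylinder at the cusp. Push it forward to the modular curve. By Mellin inversion, its harmonic projection is
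\[R\,\frac{dx\wedge dy}{y^2}=4\pi R\,\kappa,\qquad\text{where }\kappa=\frac{dx\wedge dy}{4\pi y^2}.\]
The form $\kappa$ is the Chern form of the Hodge bundle, so it defines a rational class on the compactified curve. Therefore $4\pi R=2\pi^2/\zeta(2)$ is rational.

In general $a(\frac12)$ acquires $m$ further powers of $\pi$, and the residue acquires the factor $Q^S(\hf,\tau)$. The two powers of $\pi$ seen here still cancel $\zeta(2)$.

\section{Results at the archimedean places}\label{secarch}

\subsection{Setup: Coefficients and intertwining operators}

The map $\beta\mapsto\alpha-\beta$ permutes the roots in $\mf n_1$ and changes the sign of $h_\beta$. It follows that $\rho=\rho_H+\frac{m+1}2\alpha$. In formulas involving weights, $\alpha$ is taken at every embedding of $F$. Since $m$ is even, the two weights
\[x^\pm=\mu+\rho_H\mp\hf\alpha\]
are congruent to $\rho$ modulo the root lattice. They are Weyl conjugate, and regular by \eqref{A2}. Let $E$ be the irreducible representation of $G(F\otimes\C)$ with this infinitesimal character. By Kostant's theorem, $H^*(\mf n,E)$ contains the $M$-modules
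\[U^-=U\otimes\alpha^{-m/2},\qquad U^+=U\otimes\alpha^{-m/2-1}\]
once each, in the respective degrees $\ell^-=m[F:\Q]$ and $\ell^+=(m+1)[F:\Q]$.

The representations $I_\infty(\pm\frac12)$ have the infinitesimal character of $E^\vee$. Let $\mf m^1\subset\mf m$ be the kernel of $dt$. Then \cite[III.3.3]{BW} gives
\begin{equation}\label{eqBW}
H^*(\mf g,K;I_\infty(\pm\hf)\otimes E)\cong H^{*-\ell^\pm}\bigl(\mf m^1,K_M;\tau_\infty|\alpha|^{(m+1\pm1)/2}\otimes U^\pm\bigr)\otimes{\textstyle\bigwedge^*}(\C\,dt).
\end{equation}

Let $v$ be archimedean. We use the normalization of \cite[Theorem 2.1 and \S3]{Ar}:
\begin{equation}\label{eqnorm}
\cM_v(s)=c_v\,\frac{L(s,\tau_v,r)\,\zeta_v(2s)}{L(s+1,\tau_v,r)\,\zeta_v(2s+1)}\,R_v(s).
\end{equation}
The $K$-finite matrix coefficients of $R_v(s)$ are rational functions of $s$, holomorphic for $\re s\geq0$, and
\[R_v(-s)R_v(s)=1,\qquad R_v(s)^*=R_v(\bar s).\]
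The constant $c_v>0$ compares our measure on $N(F_v)$ with Arthur's, and is independent of $\tau$. His measure is the Euclidean measure defined by the Killing form and $\theta$, times an algebraic constant. So $c_\infty$ is algebraic when $F=\Q$.

For $\re s>0$, the operator $\cM_v(s)$ is holomorphic and its image is the Langlands quotient $J_v(s)$. The lowest $K$-types of $I_v(s)$ have multiplicity one and all occur in $J_v(s)$ \cite[\S\S6.5--6.6]{Vo}.

\subsection{The Langlands quotient}

Fix an archimedean place $v$ and put $J_v=J_v(\frac12)$. In this subsection $H^*(V)$ denotes the relative Lie algebra cohomology of $V\otimes E_v$, for the connected maximal compact subgroup.

\begin{proposition}\label{propJ}
\begin{enumerate}
\item[(a)] $J_v$ is unitary.
\item[(b)] All other constituents of $I_v(\pm\frac12)$ are tempered.
\item[(c)] $H^*(I_v(-\frac12))$ is nonzero, and in its lowest nonzero degree it equals $H^*(J_v)$.
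\item[(d)] $J_v$ is not generic, and $J_v(s)$ is not unitary for any real $s>\frac12$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The only roots orthogonal to $\mu+\rho_H$ are $\pm\alpha$. Hence the $R$-group of $I_v(0)$ is a quotient of the group generated by the reflection in $\alpha$. The factor $\zeta_v(2s)$ in \eqref{eqnorm} shows that the Plancherel factor of $\alpha$ vanishes at $0$. So the $R$-group is trivial and $I_v(0)$ is irreducible \cite{KS}. For $0<s<\frac12$, no root in $\mf n$ is integral for the infinitesimal character, so $I_v(s)$ is again irreducible \cite{SV}. The Hermitian operators $R_v(s)$ are therefore invertible on $[0,\frac12)$ and scalar at $0$. By continuity $R_v(\frac12)$ is semidefinite.

(b) Let $\nu$ be the differential of $|\alpha|_v^{1/2}$. Suppose another constituent has Langlands exponent $\nu'\neq0$. By \cite[IV.4.13]{BW}, $\re\nu'$ is strictly below $\nu$ in the dominance order. Both are dominant, so $\|\re\nu'\|<\|\nu\|$.

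Write the infinitesimal character of this constituent as a weight $\Lambda'$ of the $\theta$-stable Cartan subalgebra of its Langlands data. As $\Lambda'$ is real, we have $2\nu'=\Lambda'-\theta\Lambda'$. Now $\Lambda'$ is congruent to $\rho$ modulo the root lattice, and automorphisms of the root system preserve this coset. Thus $2\nu'$ is a nonzero element of the root lattice. If $v$ is complex, then $\theta$ exchanges the two simple factors, so both components of $2\nu'$ are nonzero. In a simply laced root lattice the roots are the shortest nonzero vectors. Hence $\|\nu'\|\geq\|\nu\|$, a contradiction.

(c) An irreducible unitary representation of a connected semisimple group with the infinitesimal character of a finite dimensional representation is a module $A_{\mf q}(\lambda)$ \cite{SR}. So the restriction of $J_v$ to $G(F_v)^\circ$ is a sum of such modules. They are not tempered, so the Levi factor $\mf l$ of $\mf q$ has noncompact derived algebra.

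Let $\mf s$ be the $(-1)$-eigenspace of $\theta$ at $v$, let $\ell_0$ be the difference between the ranks of $G(F_v)$ and its maximal compact subgroup, and put $q_0=\frac12(\dim\mf s-\ell_0)$. By \cite{VZ}, the cohomology of $A_{\mf q}(\lambda)$ begins in degree
\[\hf\bigl(\dim\mf s-\dim(\mf l\cap\mf s)\bigr)<q_0.\]
Tempered representations have no cohomology below $q_0$ \cite[III.5]{BW}. By (b), the map $H^i(J_v)\to H^i(I_v(-\frac12))$ is bijective for $i<q_0$, and (c) follows.

(d) Since $\mf l$ is not abelian, $A_{\mf q}(\lambda)$ does not have maximal Gelfand--Kirillov dimension, so it is not generic \cite{Ko}. Its cochains take values in its lowest $K$-type \cite{VZ}. That $K$-type occurs in $J_v(s)$ for all $s>0$, so $J_v(s)\otimes E_v$ has nonzero cochains. If $J_v(s)$ is unitary, Kuga's lemma \cite[II.2]{BW} shows that the Laplacian acts on them by a positive multiple of $\frac14-s^2$. The Laplacian is nonnegative, so $s\leq\frac12$.
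\end{proof}

\subsection{The K\"ahler form}\label{seckahler}

In this subsection $F=\Q$ and $G(\R)$ is Hermitian. Let $d$ and $q$ be the complex dimensions of the symmetric spaces of $G$ and $H$, so that $d=q+m+1$. We identify
\[\mf g/\mf k=\mf s_H\oplus\mf a\oplus\mf n_1\oplus\mf n_2,\]
where $\mf s_H$ is the tangent space for $H$ and $\mf a=\operatorname{Lie}A$. Fix a nonzero rational $\eta\in\mf n_2^*$.

Let $\kappa$ be the invariant Chern form of the canonical bundle. It is a multiple of $(Y,Y')\mapsto(Z,[Y,Y'])$, where $Z$ spans the center of $\mf k$ and $(\,,)$ is the Killing form. The element $\alpha^\vee(-1)\in K$ fixes $Z$ and acts by $-1$ on $\mf n_1$, so $(Z,\mf n_1)=0$. As $\kappa$ is nondegenerate, it follows that $(Z,\mf n_2)\neq0$ and
\begin{equation}\label{eqkappa}
\kappa=c\,dt\wedge\eta+(\text{terms without }dt),\qquad c\neq0.
\end{equation}
Since $\theta$ is defined over $\Qb$, we have $\pi c\in\Qb$. Moreover $K_M$ fixes $Z$, so $\alpha$ is trivial on $K_M$.

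Kostant realizes $U^\pm$ inside $\bigwedge^*\mf n^*\otimes E$. The highest weight vector is an extremal vector of $E$, tensored with the wedge of the dual root vectors for the positive roots on which $x^\pm$ is negative. For $x^-$, these are the $\beta$ with $h_\beta<0$. For $x^+$, they are the same roots together with $\alpha$. Since $x^+=x^--\alpha$, the extremal weight is the same in both cases. Therefore
\begin{equation}\label{eqeta}
U^+=\eta\wedge U^-.
\end{equation}

Evaluation at the identity identifies the cochains of $I_\infty(s)\otimes E$, for every $s$, with
\[\Hom_{K_M}\bigl({\textstyle\bigwedge^*}(\mf g/\mf k),\tau_\infty\otimes E\bigr).\]
Let $\xi\in\Hom_{K_M}(\bigwedge^q\mf s_H,\tau_\infty\otimes U)$. Using a fixed identification of $U$ with $U^-$, it defines a cochain $b_\xi$ of degree $d-1$. We call $\xi$ \textit{pure} if it takes values in a single irreducible summand of the restriction of $\tau_\infty$ to $M(\R)\cap G(\R)^\circ$. Pure elements span the space of all $\xi$, and this space is nonzero by \eqref{eqBW} and Proposition \ref{propJ}(c).

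\begin{proposition}\label{propb}
\begin{enumerate}
\item[(a)] $\kappa\wedge b_\xi=c\,dt\wedge\eta\wedge b_\xi$.
\item[(b)] If $\xi$ is pure, then $\cM_\infty(\frac12)b_\xi=\pm a\,b_\xi$, where
\[a=c_\infty\,\pi\prod_{h_\beta>0}\frac{2\pi}{h_\beta+\frac12}.\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{propJ}(b), the constituents of $I_\infty(\frac12)$ other than $J_\infty$ are discrete series. They have cochains only in degree $d$. So $I_\infty(\frac12)$ and $J_\infty$ have the same cochains in all other degrees; compare \cite[\S2.4]{Mu}. The differential for the unitary module $J_\infty$ is zero. Hence the cochains of degree $d+1$ for $I_\infty(\frac12)$ coincide with its cohomology in that degree. By \eqref{eqBW} and \eqref{eqeta}, each of them is of the form $dt\wedge\eta\wedge b_{\xi'}$. In particular $\kappa\wedge b_\xi$ has no terms without $dt$, and (a) follows from \eqref{eqkappa}.

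For (b), restrict to $G(\R)^\circ$ and take the summand of $I_\infty(s)$ determined by $\xi$. It is preserved by $R_\infty(s)$, because $w_0\in K$. By the previous paragraph and \cite{VZ}, the cochain $b_\xi$ takes values in the lowest $K$-type of this summand. There $R_\infty(s)$ acts by a rational function of $s$. This function has no zeros or poles in $\re s>0$, has absolute value $1$ on $\re s=0$, and is inverted by $s\mapsto-s$. So it is the constant $\pm1$. It remains to evaluate \eqref{eqnorm} at $s=\frac12$, using
\[L(s,\tau_\infty,r)=\prod_{h_\beta>0}\Gamma_\C(s+h_\beta),\qquad \zeta_\infty(1)/\zeta_\infty(2)=\pi.\qedhere\]
\end{proof}

\section{Heisenberg Eisenstein series}

\subsection{Preliminaries on poles}

Let $F$ be arbitrary again. For a flat section $\phi$ of $I(s)$, the Eisenstein series $\Eis(\phi,s)$ has constant term $\phi+\cM(s)\phi$ along $P$. In $\re s>0$, its poles are those of $\cM(s)\phi$, they are simple, and the residues are square integrable \cite[IV.1, IV.3]{MW}. From now on all sections are fixed by $K^S$. On such sections, the Gindikin--Karpelevich formula \cite{La} reads
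\begin{equation}\label{eqGK}
\cM(s)=Q^S(s,\tau)\,\frac{\zeta_F^S(2s)}{\zeta_F^S(2s+1)}\,\bigotimes_{v\in S}\cM_v(s).
\end{equation}
No local operator vanishes identically at any $s$, as one sees from sections supported in the open Bruhat cell.

Let $e(\tau)\geq0$ be the sum, over the finite $v\in S$, of the orders of the poles of $\cM_v(s)$ at $\frac12$. Let $n(\tau)$ be the order of vanishing of $Q^S(s,\tau)$ at $\frac12$. We say that $\tau$ \textit{has a pole} if some $\Eis(\phi,s)$ has a pole at $\frac12$.

\begin{lemma}\label{lemorders}
We have $n(\tau)\geq e(\tau)$, with equality if and only if $\tau$ has a pole. In particular, this condition depends only on $\tau_f$. If $\tau'$ is a $\sigma$-conjugate of $\tau$, then $e(\tau')=e(\tau)$.
\end{lemma}

\begin{proof}
The archimedean operators are holomorphic at $\frac12$. So the order of the pole of \eqref{eqGK} is $1-n(\tau)+e(\tau)$, and this is at most $1$.

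At a finite place $v$, put $z=q_v^{1/2-s}$. The source and target of $\cM_v(s)$ are the unnormalized inductions of
\[\tau_v|\alpha|^{m/2+1}z^{\mathrm{val}(\alpha)}\qquad\text{and}\qquad\tau_v|\alpha|^{m/2}z^{-\mathrm{val}(\alpha)}.\]
The exponents of $|\alpha|$ are integers, so the formation of both families commutes with $\sigma$. By \cite[IV.1]{Wd}, the operator is rational in $z$, and it is the unique intertwining map for which $(\cM_v\phi)(1)$ is given by the usual integral when $\phi$ is supported in the open cell. That integral is a finite sum with rational weights. Hence the formation of $\cM_v$ also commutes with $\sigma$, and the order of its pole at $z=1$ is preserved.
\end{proof}

\begin{lemma}\label{lemedge}
The function $L^S(s,\tau)$ is holomorphic at $\frac32$ and at $\frac12$. If $\tau$ is globally generic or tempered outside $S$, then $L^S(\frac32,\tau)\neq0$.
\end{lemma}

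\begin{proof}
Suppose there is a pole at $\frac32$, and let $s_1$ be the largest pole in $\frac32+\Z_{\geq0}$. Then \eqref{eqGK} has a pole at $s_1$. The residues form a unitary representation with archimedean components $J_v(s_1)$, contradicting Proposition \ref{propJ}(d). Holomorphy at $\frac12$ now follows from $n(\tau)\geq0$.

If $\tau$ is tempered outside $S$, the Euler product converges absolutely at $\frac32$. Suppose that $\tau$ is generic. By \cite[Chapter 7]{Sh}, the Whittaker coefficient of $\Eis(\phi,s)$ is
\[L^S(s+1,\tau)^{-1}\,\zeta_F^S(2s+1)^{-1}\prod_{v\in S}W_v(\phi_v,s).\]
The Jacquet integrals $W_v$ are entire, and can be made nonzero at $\frac12$ by the choice of $\phi$. A zero of $L^S(s,\tau)$ at $\frac32$ would thus produce a generic residue at $\frac12$, again contradicting Proposition \ref{propJ}(d).
\end{proof}

\subsection{Galois invariance}

Consider the spaces
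\[X=G(F)\backslash G(\A)/K,\qquad X_P=P(F)\backslash G(\A)/K,\qquad X_M=M(F)\backslash M(\A)/\R_{>0}K_M,\]
where $\R_{>0}$ is embedded diagonally in $A(F_\infty)$. Their cohomology is understood as a direct limit over neat levels. At each such level $X_P\to X$ is a covering. We write $\mathrm{res}$ for pullback along it; on automorphic forms it is given by the constant term.

The theorems of van Est and Kostant decompose $H^*(X_P,E)$ as the sum of the unnormalized inductions of the groups $H^*(X_M,V)$, with a shift of degree. Here $V$ runs over the constituents of $H^*(\mf n,E)$; see \cite[\S4.2]{HR}. This decomposition and the map $\mathrm{res}$ commute with $\Aut(\C)$.

Let $C(\tau_f)\subset H^*(X_P,E)$ be the subspace induced from the $\tau_f|\alpha|^{m/2}$-isotypic part of the interior cohomology $H_!^*(X_M,U^-)$. Then $\sigma$ carries $C(\tau_f)$ to the corresponding subspace $C({}^\sigma\tau_f)$ for ${}^\sigma E$.

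\begin{lemma}\label{lemcusp}
Assume \eqref{A3}. Then $\tau$ has a $\sigma$-conjugate. The ${}^\sigma\tau_f$-isotypic part of the interior cohomology of $H$ with coefficients in ${}^\sigma U$ is spanned by classes of $\sigma$-conjugates of $\tau$. Likewise $C({}^\sigma\tau_f)$ is induced from such classes.
\end{lemma}

\begin{proof}
Interior cohomology contains cuspidal cohomology \cite{Bo}, and lies in the image of the cohomology of the discrete spectrum \cite[\S3.2]{HR}. An automorphic representation of $M(\A)$ which is trivial on $A(\A_f)$ descends to $H(\A)$, by weak approximation. So it suffices to show that a discrete representation of $H(\A)$, cohomological for ${}^\sigma U$ and with finite part ${}^\sigma\tau_f$, is cuspidal and tempered at infinity.

If $\mu$ is regular, it is tempered at infinity by \cite{VZ}, and hence cuspidal by \cite{Wl}. If $H=PGL_6$, its finite components are generic, so it is cuspidal by \cite{MW89}. Its archimedean components are then generic and cohomological, hence tempered.
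\end{proof}

\begin{proposition}\label{propcriterion}
Assume \eqref{A3}. Then $\tau$ has a pole if and only if there is a class $x\in H^*(X,E)^{K^S}$ such that $\mathrm{res}(x)$ is a nonzero element of $C(\tau_f)$.
\end{proposition}

\begin{proof}
Suppose that $\tau$ has a pole. The constant term embeds the space of residues in $I(-\frac12)$, with image $J_\infty\otimes\mathcal L_f$ for some nonzero subspace $\mathcal L_f$ of $I_f(-\frac12)$. By Proposition \ref{propJ}(c) and the K\"unneth formula, the cohomology of $I_\infty(-\frac12)\otimes E$ in its lowest degree comes from $J_\infty$. In \eqref{eqBW}, classes of that degree do not involve $dt$. They are therefore cuspidal classes on $X_M$, and these inject into $H^*(X_M,U^-)$. Tensoring one of them with a nonzero vector of $\mathcal L_f$ gives the required $x$.

Conversely, let $x$ be given, and suppose that $\tau$ has no pole. The groups $H^*(X,E)$ and $H^*(X_P,E)$ are computed by automorphic forms \cite{Fr}. They decompose by cuspidal support \cite{FS}, compatibly with $\mathrm{res}$. By Lemma \ref{lemcusp} with $\sigma=1$, we may discard all components of $x$ except those with support $\tau''|\alpha|^{1/2}$, where $\tau''$ satisfies \eqref{A1} and $\tau''_f\cong\tau_f$. By Lemma \ref{lemorders}, none of these $\tau''$ has a pole.

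The $K^S$-fixed forms with such a support are spanned by the Taylor coefficients at $\frac12$ of the corresponding Eisenstein series \cite[Theorem 1.4]{FS}. The part of the constant term with exponent $+\frac12$ takes a Taylor coefficient of $\Eis(\phi,s)$ to the same Taylor coefficient of $\phi$. It is therefore an isomorphism onto the $K^S$-fixed part of the representation induced from the $\tau''$-isotypic cusp forms, tensored with $|\alpha|^{1/2}\C[t]$. The cohomology of the latter is a direct summand of the $U^+$-part of $H^*(X_P,E)$. But $\mathrm{res}(x)$ has no $U^+$-part. Hence $x=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Conjugates exist by Lemma \ref{lemcusp}, and they satisfy \eqref{A1}--\eqref{A3}. Suppose that $Q^S(\hf,\tau)\neq0$. By Lemma \ref{lemorders}, $e(\tau)=0$ and $\tau$ has a pole. Applying $\sigma$ to the class given by Proposition \ref{propcriterion} shows that $\tau'$ has a pole. Thus
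\[n(\tau')=e(\tau')=e(\tau)=0.\]
The converse follows by using $\sigma^{-1}$. This proves (a), and (b) follows from (a) and Lemma \ref{lemedge}.
\end{proof}

\subsection{Algebraicity}

We return to the setting of Section \ref{seckahler}. Let $IH^*(E)$ be the intersection cohomology of the Baily--Borel compactification $X^*$ of $X$. It is isomorphic to $L^2$-cohomology \cite{Lo,SS}, and its classes are represented by harmonic forms with square integrable automorphic coefficients \cite{BC}. This isomorphism respects the maps
\[H_c^*(X,E)\to IH^*(E)\to H^*(X,E),\]
and identifies the intersection pairing with integration. We also need to compare Lefschetz operators.

\begin{lemma}\label{lemlef}
Exterior multiplication by $\kappa$ on $IH^*(E)$ is the cup product with a class in $H^2(X^*,\Q)$.
\end{lemma}

\begin{proof}
A power $\mathcal K$ of the canonical bundle extends to a line bundle on $X^*$ \cite{BB}. Let $\mathcal B^\bullet$ be the complex of sheaves on $X^*$ of forms on $X$ which are locally bounded together with their differentials. It contains the constants and acts on the $L^2$-complex. So it is enough to show that $c_1(\mathcal K)$ and the Chern form of $\mathcal K$ agree in the hypercohomology of $\mathcal B^\bullet$.

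Given local frames $s_i$, the usual \v Cech comparison of the two uses only $\log(s_i/s_j)$ and $\partial\log\|s_i\|^2$. It takes place in $\mathcal B^\bullet$ if each $d\log\|s_i\|$ is locally bounded. Near a point of a rational boundary component, a frame is given by a power of the coordinate volume form, in a realization as a Siegel domain of the second kind adapted to that component. This domain has a transitive group of affine automorphisms, each of which multiplies the frame by a constant. Hence $d\log\|s_i\|$ has constant length.
\end{proof}

By hard Lefschetz, $\kappa:IH^{d-1}(E)\to IH^{d+1}(E)$ is bijective. By the lemma, its inverse commutes with $\Aut(\C)$. The same is true of the map
\[j:H_c^{d+1}(X_P,E)\to H_c^{d+1}(X,E)\to IH^{d+1}(E),\]
whose first arrow is pushforward along the covering. The transpose of $j$ is restriction to $X_P$.

\subsubsection*{Classes at the cusp}

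Put $X_H=X_M/A(\A_f)$, and consider the finite dimensional space
\[W=\Hom_{H(\A_f)}\bigl(\tau_f,H_c^q(X_H,U)\bigr).\]
As $\alpha$ is trivial on $K_M$, the function $|\alpha|^k$ is a rational flat section of the local system $\alpha^{-k}$, for every $k\in\Z$. So the Kostant decomposition attaches to each $u\in W$ two maps
\[u^-:I_f(-\hf)\to H^{d-1}(X_P,E),\qquad u^+:I_f(\hf)\to H_c^{d+1}(X_P,E).\]
The first uses $U^-$ and forgets supports. The second uses $U^+=\eta\wedge U^-$ and the class of $f(t)\,dt$, where $f\in C_c^\infty(\R)$ has integral $1$.

We make the same definitions for $\tau^\vee$, $U^\vee$ and $E^\vee$, obtaining a space $W'$. We pair $U$ with $U^\vee$ by wedging their images in $\bigwedge^m\mf n^*\otimes E$ and $\bigwedge^m\mf n^*\otimes E^\vee$ with $\eta$, and dividing by a rational volume form on $\mf n$. Poincar\'e duality on $X_H$ then gives a pairing $\langle u,u'\rangle$ on $W\times W'$, which may be degenerate. With compatible rational measures, integration over the fibers gives
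\begin{equation}\label{eqpair}
\int_{X_P}u^-(\psi)\,u'^+(\phi')=\pm\langle u,u'\rangle\langle\psi,\phi'\rangle,\qquad
\int_{X_P}u^+(\phi)\,u'^-(\psi')=\pm\langle u,u'\rangle\langle\phi,\psi'\rangle.
\end{equation}
The last factor in each formula is the natural pairing of induced representations, and the signs depend only on degrees.

Cusp forms are rapidly decreasing, so they define classes with compact support \cite{Bo}. In this way each $\xi$ as in Section \ref{seckahler} gives an element $u_\xi\in W$. The classes $u_\xi^-(\psi)$ and $u_\xi^+(\phi)$ are represented by
\[b_\xi\otimes\psi\qquad\text{and}\qquad f(t)\,dt\wedge\eta\wedge b_\xi\otimes\phi.\]

\subsubsection*{The main computation}

Assume that $Q^S(\hf,\tau)\neq0$. Then $e(\tau)=0$, so
\[\mathcal N=\bigotimes_{p\in S,\ p<\infty}\cM_p(\hf)\]
is a well defined nonzero operator on $I_f(\frac12)^{K^S}$. Since $r$ is self-dual, the same holds for $\tau^\vee$, and the two operators are transposes of each other. With $a$ as in Proposition \ref{propb}, put
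\begin{equation}\label{eqlambda}
\lambda(\tau)=\frac ac\,Q^S(\hf,\tau)\,\frac{\Res_{s=1/2}\zeta^S(2s)}{\zeta^S(2)}=k\,\gamma\,\pi^mQ^S(\hf,\tau),\qquad\gamma=\frac{c_\infty}{\pi c}\in\Qb^\times.
\end{equation}
Here $k\in\Q^\times$ depends only on $S$ and the numbers $h_\beta$.

\begin{proposition}\label{propmain}
For pure $\xi$ and all $\phi\in I_f(\frac12)^{K^S}$, we have
\[\mathrm{res}\bigl(\kappa^{-1}j\,u_\xi^+(\phi)\bigr)=\pm\lambda(\tau)\,u_\xi^-(\mathcal N\phi),\]
with a sign depending only on $\xi$.
\end{proposition}

\begin{proof}
Write $\mathcal R$ for the map taking a vector $\Phi\in I(\frac12)$ to the residue of its Eisenstein series at $\frac12$. Consider the pseudo-Eisenstein series
\[g\mapsto\sum_{\delta\in P(\Q)\backslash G(\Q)}f(t(\delta g))\,\Phi(\delta g).\]
By Langlands' contour shift \cite[IV.3]{MW}, its projection to the discrete spectrum is the sum of the residues, in $\re s>0$, of
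\[\Eis(\Phi,s)\int_\R f(t)e^{(1/2-s)t}\,dt.\]
Distinct poles have distinct Casimir eigenvalues, and the term at $\frac12$ is $\mathcal R(\Phi)$. Let $\varphi'$ be a square integrable automorphic form with the infinitesimal character of $E$. Unfolding gives
\[\int_{P(\Q)\backslash G(\A)}f(t)\,\Phi\,\varphi'=\int_{G(\Q)\backslash G(\A)}\mathcal R(\Phi)\,\varphi'.\]
Apply this to the coefficients of the harmonic forms representing $IH^{d-1}(E^\vee)$. Since the intersection pairing is perfect, we obtain
\begin{equation}\label{eqpush}
j\,u_\xi^+(\phi)=\bigl[\mathcal R(dt\wedge\eta\wedge b_\xi\otimes\phi)\bigr].
\end{equation}

Now put $\omega=\mathcal R(b_\xi\otimes\phi)$. This form is square integrable, and it is harmonic by Kuga's lemma. By Proposition \ref{propb}(a), the right hand side of \eqref{eqpush} is $c^{-1}[\kappa\wedge\omega]$. Hence
\[\kappa^{-1}j\,u_\xi^+(\phi)=c^{-1}[\omega].\]
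The constant term of $\omega$ is the residue of $\cM(s)(b_\xi\otimes\phi)$ at $\frac12$. By \eqref{eqGK} and Proposition \ref{propb}(b), it equals $\pm c\,\lambda(\tau)\,b_\xi\otimes\mathcal N\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
If $Q^S(\hf,\tau)=0$, then (a) is trivial and (b) follows from Theorem \ref{thmA}. So assume that it is nonzero.

The representation $\tau_f$ has a model over $\Qb$, since it occurs in Betti cohomology. Hence so do $W$ and $W'$. By the proof of Lemma \ref{lemorders}, $\mathcal N$ is defined over $\Qb$. Choose $\Qb$-rational vectors $\phi$ and $\phi'$, for $\tau$ and $\tau^\vee$ respectively, with $\langle\mathcal N\phi,\phi'\rangle=1$. Define a bilinear form on $W\times W'$ by
\[B(u,u')=\int_X\kappa^{-1}j\,u^+(\phi)\cdot j\,u'^+(\phi')=\int_Xj\,u^+(\phi)\cdot\kappa^{-1}j\,u'^+(\phi').\]
Both $B$ and $\langle\,,\rangle$ are defined over $\Qb$. Let $u_0=u_\xi\in W$ and $u_0'=u_{\xi'}\in W'$ come from pure elements for $\tau$ and $\tau^\vee$. Proposition \ref{propmain} and \eqref{eqpair} give signs $\epsilon$ and $\epsilon'$ such that
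\begin{equation}\label{eqeigen}
B(u_0,\cdot)=\epsilon\lambda(\tau)\langle u_0,\cdot\rangle,\qquad B(\cdot,u_0')=\epsilon'\lambda(\tau)\langle\cdot,u_0'\rangle.
\end{equation}

The Poincar\'e pairing between the classes of $\tau$ and those of $\tau^\vee=\bar\tau$ is perfect, so we can arrange that $\langle u_0,u_0'\rangle\neq0$. Taking orthogonal complements for $\langle\,,\rangle$, write
\[W=\C u_0\oplus(u_0')^\perp,\qquad W'=\C u_0'\oplus u_0^\perp.\]
By \eqref{eqeigen}, the pencil $B-z\langle\,,\rangle$ is block diagonal for these decompositions. Its first block is $(\epsilon\lambda(\tau)-z)\langle u_0,u_0'\rangle$. So its rank at $z=\epsilon\lambda(\tau)$ is smaller than its generic rank. In bases defined over $\Qb$, the number $\epsilon\lambda(\tau)$ is therefore a root of a nonzero minor, which belongs to $\Qb[z]$. By \eqref{eqlambda}, this proves (a).

For (b), apply $\sigma$ to all the data. This gives the spaces and forms attached to ${}^\sigma\tau_f$ and ${}^\sigma U$. The first identity in \eqref{eqeigen} becomes
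\[B(\sigma u_0,\cdot)=\epsilon\,\sigma(\lambda(\tau))\,\langle\sigma u_0,\cdot\rangle.\]
The image of $\sigma u_0$ in interior cohomology is nonzero, and it is cuspidal by Lemma \ref{lemcusp}. So it pairs nontrivially with some $u_1'$ coming from a pure element for the contragredient of a $\sigma$-conjugate $\tau'$. By Theorem \ref{thmA}, $Q^S(\hf,\tau')\neq0$, so the second identity in \eqref{eqeigen} applies to $u_1'$. Computing $B(\sigma u_0,u_1')$ in both ways gives
\[\sigma(\lambda(\tau))=\pm\lambda(\tau').\]
Finally, $k$ is the same for $\tau$ and $\tau'$, and $Q^S(s,\tau')$ does not depend on the choice of the $\sigma$-conjugate. So (b) follows from \eqref{eqlambda}.
\end{proof}

\subsection{Examples}

\begin{example}
Let $G$ be split of type $E_6$. Let $\tau$ be a regular algebraic cuspidal representation of $GL_6(\A)$ with trivial central character, not necessarily self-dual. Then \eqref{A1} and \eqref{A3} hold. If $(a_1,\dots,a_6)$ is the infinitesimal character at an embedding of $F$, then \eqref{A2} asks that $|a_i+a_j+a_k|\geq\frac32$ for all distinct $i,j,k$. When this holds at every embedding, Theorem \ref{thmA} gives
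\[L^S(\hf,\tau,{\textstyle\bigwedge^3})=0\iff L^S(\hf,{}^\sigma\tau,{\textstyle\bigwedge^3})=0.\]
\end{example}

\begin{example}\label{exhol}
Let $G$ be the adjoint group of type $E_7$ and $\Q$-rank $3$ which acts on the exceptional tube domain. Then $d=27$, and $H$ is the group $PGSO$ of the even unimodular lattice of signature $(2,10)$. Suppose that $\tau$ is generated by a holomorphic cusp form of even scalar weight $k\geq18$ and arbitrary level. Its infinitesimal character is $(k-5,4,3,2,1,0)$, so the $h_\beta$ are the numbers
\[\hf\bigl(\pm(k-5)\pm4\pm3\pm2\pm1\bigr).\]
They have absolute value at least $\frac12(k-15)\geq\frac32$. Theorem \ref{thmB}(a) therefore applies to the half-spin $L$-function, and gives
\[\pi^{16}\lim_{s\to1/2}\frac{L^S(s,\tau,\mathrm{spin})}{L^S(s+1,\tau,\mathrm{spin})}\in\Qb.\]
\end{example}

\end{document}
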